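\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{keylem}[thm]{Key Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Alexandrov spaces have at most exponentially many\\ disjoint extremal subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
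\maketitle

\begin{abstract}
We prove that a nonnegatively curved Alexandrov space of dimension $n$ contains at most $C^n$ pairwise disjoint extremal subsets, where $C$ is an absolute constant, and we extend this to an arbitrary lower curvature bound.
It follows that an $n$-dimensional crystallographic group has at most $C^n$ conjugacy classes of maximal finite subgroups.
This is Lebedeva's conjectured bound $2^n$, up to the base of the exponential.
\end{abstract}

\section{Introduction}

A nonempty closed subset $F$ of an Alexandrov space is called \emph{extremal} if for each $q\notin F$ every point of local minimum of $\dist_q|_F$ is a critical point of $\dist_q$.
This notion is due to Perelman and Petrunin \cite{PP}.
The main examples are boundaries and the closures of the singular strata of orbit spaces.
All Alexandrov spaces below are complete and finite-dimensional.

Adapting a volume argument of Danzer and Gr\"unbaum \cite{DG}, Perelman \cite{Per} bounded by $2^n$ the number of one-point extremal subsets in a compact nonnegatively curved space of dimension $n$.
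Lebedeva \cite{Leb} classified the spaces where equality holds.
For a crystallographic group $\Gamma$, the extremal points of $\RR^n/\Gamma$ correspond to those maximal finite subgroups of $\Gamma$ that fix a single point.
The other maximal finite subgroups give extremal subsets of positive dimension, and the volume argument does not apply to them.
Let $M(\Gamma)$ be the number of conjugacy classes of all maximal finite subgroups of $\Gamma$.

\begin{conj}[{\cite[Section 8]{Leb}}]\label{conj}
If $\Gamma$ is a crystallographic group acting on $\RR^n$, then $M(\Gamma)\le 2^n$.
\end{conj}

This is still listed as open in the lectures of Kapovitch, Lebedeva and Petrunin \cite[9.11]{KLP}.
The geometric problem behind it is to count pairwise disjoint extremal subsets of arbitrary dimension.
A compact space has finitely many extremal subsets \cite[3.6]{PP}.
Fujioka \cite{Fuj} bounded their number in terms of the dimension, the diameter and the lower curvature bound, and in terms of the dimension alone for nonnegative curvature; he also records an unpublished result of Petrunin to this effect.
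His proof uses compactness and does not estimate the growth in $n$.
Apart from extremal points, a sharp bound is known for boundary strata, see \cite{Wor}.
To our knowledge, no exponential bound was known even for $M(\Gamma)$.

We prove the following three theorems.

\begin{thm}\label{main1}
An $n$-dimensional nonnegatively curved Alexandrov space contains at most $C^n$ pairwise disjoint extremal subsets.
One can take $C=e^{24000}$.
\end{thm}

The vertices of a cube show that exponential growth is the right order.
Distinct minimal extremal subsets are disjoint, so there are at most $C^n$ of them.
Nonempty relatively open and closed subsets of an extremal subset are extremal, so every extremal subset has at most $C^n$ connected components.

\begin{thm}\label{main2}
There is an absolute constant $C_1$ such that, in an $n$-dimensional Alexandrov space with curvature $\ge-1$, a ball of radius $R$ meets at most $C_1^n\cdot e^{(n-1)R}$ pairwise disjoint extremal subsets.
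\end{thm}

The rate $e^{(n-1)R}$ is also optimal, see Section~\ref{sec:hyp}.

\begin{thm}\label{main3}
Let $C$ be the constant of Theorem~\ref{main1}.
\begin{enumerate}
\item If a group $\Gamma$ acts on $\RR^n$ properly discontinuously by isometries, then $M(\Gamma)\le C^n$.
\item If $\Gamma$ is a virtually polycyclic group of Hirsch length $n$, then $M(\Gamma)\le C^n$.
\item Let a compact group $G$ act by isometries on a nonnegatively curved Alexandrov space $A$, and let $n=\dim A/G$.
Then there are at most $C^n$ conjugacy classes of maximal isotropy groups, and the fixed point set of $G$ has at most $C^n$ components.
\end{enumerate}
\end{thm}

We do not obtain the base $2$, so Conjecture~\ref{conj} itself remains open.
The constants have not been optimized.
For a torus or a finite $p$-group acting on a closed manifold, an exponential bound on the number of fixed components would follow by Smith theory from the bound $2^n$ on the total Betti number proposed by Gromov \cite{Gro}.
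Part 3 gives such a bound unconditionally and for all compact groups.

\medskip\noindent\textbf{Idea of the proof.}
Perelman's argument needs points that are critical for one another.
The point of an extremal subset closest to $q$ is critical for $q$, but it need not be critical for any other point.
We therefore join the given subsets by a tree with free interior nodes.
The tree nearly minimizes an energy with two terms at each scale: the squared length of the edges, and the information that the branching reveals about which subset is reached.
Minimality forces the children of a node to be spread out, in the sense of having large Gaussian width.
Extremality at the leaves forces the directions that belong to distant scales to form almost non-acute angles, on average.
Hence the widths at all scales add up inside a single copy of $\RR^n$, and the total information is $O(n)$, however many scales there are.

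That critical points at very different distances are seen at almost non-acute angles is Gromov's observation \cite{Gro}.
The energy is modelled on chaining functionals \cite{Tal} and on successive refinement in rate-distortion theory \cite{EC}.

\medskip\noindent\textbf{Structure of the paper.}
Section~\ref{sec:prelim} collects known facts.
In Section~\ref{sec:main} we reduce Theorem~\ref{main1} to Propositions~\ref{prop:short} and \ref{prop:merge} and Key Lemma~\ref{key}; these are proved in Sections~\ref{sec:opt} and \ref{sec:key}.
Theorem~\ref{main2} is proved in Section~\ref{sec:hyp} and Theorem~\ref{main3} in Section~\ref{sec:groups}.

\section{Preliminary statements}\label{sec:prelim}

\subsection{Three comparison inequalities}

In this subsection $A$ is an $n$-dimensional nonnegatively curved Alexandrov space; see \cite{BGP,Pet} for the basic theory.
Given $c,x\in A$ and a shortest path $[cx]$, we write $\log_c x\in T_c$ for the vector of length $|cx|$ tangent to it.
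The hinge comparison reads
\begin{equation}\label{eq:hinge}
|xy|^2\le |cx|^2+|cy|^2-2\langle\log_c x,\log_c y\rangle .
\end{equation}

\begin{lem}\label{lem:foot}
Let $F\subset A$ be extremal and let $p\in F$ be a closest point to $c\in A$. Then for every $x\in A$
\[|xc|^2\le|xp|^2+|pc|^2 .\]
\end{lem}

\begin{proof}
We may assume that $c\ne p\ne x$. Fix $[px]$.
Since $p$ is critical for $\dist_c$, some shortest path $[pc]$ makes an angle $\le\pi/2$ with $[px]$. Apply \eqref{eq:hinge} at $p$.
\end{proof}

The next lemma is the variance inequality for barycenters, see \cite{Oht}.

\begin{lem}\label{lem:bary}
Let $y_1,\dots,y_k\in A$ and $\lambda_1,\dots,\lambda_k\ge0$, and suppose that $c$ is a minimum point of $\sum\lambda_a\dist_{y_a}^2$. Then for every $x\in A$
\[\sum\lambda_a|xy_a|^2\le\sum\lambda_a\bigl(|xc|^2+|cy_a|^2\bigr).\]
\end{lem}

\begin{proof}
For $\xi\in T_c$ set $f(\xi)=\sum\lambda_a\langle\xi,\log_cy_a\rangle$.
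Apply \eqref{eq:hinge} to a point that tends to $c$ along a shortest path.
By minimality of $c$ we get $f\le0$ on the directions of shortest paths, and hence on $T_c$.
Every $\xi\in T_c$ has a polar vector $\xi^*$, that is, $\langle\xi,u\rangle+\langle\xi^*,u\rangle\ge0$ for all $u\in T_c$ \cite[Section 1.3]{Pet}.
Thus $f(\xi)\ge-f(\xi^*)\ge0$.
Now sum the inequalities \eqref{eq:hinge} for $y=y_a$ with weights $\lambda_a$.
\end{proof}

\begin{lem}\label{lem:log}
For a finite set $P\subset A$ and a point $o\in A$ there is a map $v\colon P\to\RR^n$ with $|v(x)|=|ox|$ and $|v(x)-v(y)|\ge|xy|$. In particular,
\begin{equation}\label{eq:V}
2\langle v(x),v(y)\rangle\le|ox|^2+|oy|^2-|xy|^2\qquad\text{for all }x,y\in P.
\end{equation}
\end{lem}

\begin{proof}
If $T_o$ is isometric to $\RR^n$, take $v=\log_o$.
Such points $o$ are dense \cite{BGP}, and the general case follows by passing to a limit.
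\end{proof}

\subsection{Gaussian width and information}

We write $\HH$ for the Shannon entropy and $\II$ for the mutual information, with natural logarithms.
We use the chain rule, the data processing inequality and Fano's inequality, see \cite{CT}.

\begin{dfn}
Let $\mu$ be a probability measure on a finite set $P$ and let $v\colon P\to\RR^n$. The \emph{width} $W(v,\mu)$ is the maximum of $\E\langle g,v(y)\rangle$ over all joint laws of a standard Gaussian vector $g\in\RR^n$ and a random point $y$ with law $\mu$.
\end{dfn}

The maximum is attained by weak compactness, and $W(v,\mu)\ge0$ since $g$ and $y$ may be independent.
The following is a rate-distortion form of Sudakov's inequality, compare Liu \cite{Liu}.
The proof by posterior sampling follows the method of Zadik \cite{Zad}; see also \cite{PZ}.

\begin{lem}\label{lem:gauss}
Let $y$ have law $\mu$, let $W=W(v,\mu)$ and let $\rho>0$. Then $y$ can be coupled with a random point $y'$ of the same law so that
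\[\II(y;y')\le W/\rho\qquad\text{and}\qquad \E|v(y)-v(y')|^2\le2\rho W.\]
\end{lem}

\begin{proof}
Put $\xi=v(y)$ and $Z_s=\sqrt s\,\xi+g$, where $g$ is a standard Gaussian vector independent of $y$.
Let $\hat\xi_s=\E[\xi\mid Z_s]$ and $q(s)=\E|\xi-\hat\xi_s|^2$.
Draw $y_s$ from the conditional law of $y$ given $Z_s$, independently of $y$ given $Z_s$.
Then $y_s$ has law $\mu$ and $\E|v(y)-v(y_s)|^2=2q(s)$. Further,
\[W\ge\E\langle g,v(y_s)\rangle=\E\langle Z_s-\sqrt s\,\xi,\hat\xi_s\rangle=\sqrt s\,\bigl(\E|\xi|^2-\E|\hat\xi_s|^2\bigr)=\sqrt s\,q(s).\]
By the formula of Guo, Shamai and Verd\'u \cite{GSV}, $\frac{d}{ds}\II(\xi;Z_s)=\frac12q(s)$. Therefore
\[\II(y;y_s)\le\II(y;Z_s)=\II(\xi;Z_s)\le\int_0^s\frac{W\,dt}{2\sqrt t}=W\sqrt s.\]
Take $s=\rho^{-2}$ and $y'=y_s$.
\end{proof}

\section{The number of disjoint extremal subsets is at most $C^n$}\label{sec:main}

In this section we derive Theorem~\ref{main1} from three statements about trees.

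\begin{notation}\label{not}
Let $F_1,\dots,F_m$, $m\ge2$, be pairwise disjoint extremal subsets of an $n$-dimensional nonnegatively curved space $A$. Set
\[h=\ln m,\qquad\eps=h/100.\]
Fix a point $c_0\in A$ and a number $r>0$ such that $\dist(c_0,F_i)^2\le\eps r^2$ for all $i$. Put $r_l=4^{1-l}r$.
\end{notation}

\begin{dfn}
A \emph{tree of depth} $L\ge2$ consists of random variables $J,U_0,\dots,U_L$, each with finitely many values, and random points $c_1,\dots,c_L\in A$ such that
\begin{enumerate}
\item $U_0$ is constant, and both $U_{l-1}$ and $c_l$ are functions of $U_l$ for $1\le l\le L$;
\item $J$ is a function of $U_L$ and is uniformly distributed in $\{1,\dots,m\}$;
\item $c_L\in F_J$.
\end{enumerate}
The values that $U_l$ takes with positive probability are the \emph{nodes of level} $l$. The nodes of level $L$ are the \emph{leaves}.
For a node $u$ of level $l-1$, we denote by $\mu_u$ the law of $c_l$ given $U_{l-1}=u$.
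We denote by $P$ the finite set of all values of $c_0,\dots,c_L$.
\end{dfn}

For a tree we put
\[h_l=\HH(J\mid U_{l-1})-\HH(J\mid U_l),\qquad d_l=\frac{\E|c_{l-1}c_l|^2}{r_l^2}.\]
Note that $h_l\ge0$ and $h_1+\dots+h_L=h$.

\begin{dfn}
The \emph{energy} of a tree is
\[\mathcal E=\sum_{l=1}^L2^{-l}(h_l+d_l).\]
A tree is \emph{balanced} if its energy cannot be decreased by changing $c_1,\dots,c_L$ while keeping $J,U_0,\dots,U_L$.
It is \emph{optimal} if it is balanced and its energy exceeds the infimum over all trees of depth $L$ by at most $2^{-L}\eps/L$.
\end{dfn}

Optimal trees exist for every $L$. Indeed, take a tree with almost minimal energy and minimize over the finitely many values of $c_1,\dots,c_L$.
The minimum is attained since $A$ is proper, the sets $F_i$ are closed and $c_0$ is fixed.

\begin{prop}\label{prop:short}
Every optimal tree satisfies $d_1+\dots+d_L\le6h$.
If $L$ is large enough, it also satisfies $h_L\le\eps$.
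\end{prop}

\begin{prop}\label{prop:merge}
Consider an optimal tree and $1\le l<L$.
Let $z$ be a random point of $A$ with finitely many values, conditionally independent of $U_L$ given $U_l$. Then
\[h_l\le\II(J;z\mid U_{l-1})+\frac{18\,\E|c_lz|^2}{r_l^2}+\frac\eps L.\]
\end{prop}

\begin{keylem}\label{key}
Consider a balanced tree. For each leaf $t$ let $v_t\colon P\to\RR^n$ satisfy \eqref{eq:V} with $o=c_L(t)$.
Let $y_1,\dots,y_{L-1}$ be random points such that the law of $y_l$ given $U_L$ is $\mu_{U_{l-1}}$. Then
\[\E\Bigl|\sum_{l=1}^{L-1}\frac{v_{U_L}(y_l)}{r_l}\Bigr|^2\le\frac{80}3\,(d_1+\dots+d_L).\]
\end{keylem}

Nothing is assumed here about the dependence between the points $y_l$.
The propositions are proved in Section~\ref{sec:opt} and the Key Lemma in Section~\ref{sec:key}.
About the space $A$, these proofs use only that it is a proper metric space in which Lemmas~\ref{lem:foot} and \ref{lem:bary} hold.

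\begin{cor}\label{cor:width}
For an optimal tree and maps $v_t$ as in Key Lemma~\ref{key},
\[\sum_{l=1}^{L-1}\frac{\E\,W(v_{U_L},\mu_{U_{l-1}})}{r_l}\le\sqrt{160\,nh}.\]
\end{cor}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\RR^n$ independent of $U_L$.
Conditionally on $U_L$, couple each $y_l$ with this same vector $g$ so that the maximum in the definition of $W(v_{U_L},\mu_{U_{l-1}})$ is attained.
Set $\xi=\sum v_{U_L}(y_l)/r_l$.
The left-hand side equals $\E\langle g,\xi\rangle\le(n\,\E|\xi|^2)^{1/2}$.
By Key Lemma~\ref{key} and Proposition~\ref{prop:short}, $\E|\xi|^2\le160h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Choose an optimal tree with $h_L\le\eps$. For each leaf $t$ let $v_t$ be the map given by Lemma~\ref{lem:log} for $o=c_L(t)$.

Fix $1\le l<L$. For a node $u$ of level $l-1$, let $w(u)$ be the minimum of $W(v_t,\mu_u)$ over the leaves $t$ descending from $u$.
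Apply Lemma~\ref{lem:gauss} to $\mu_u$ and a minimizing map $v_t$, with $\rho=r_l/6$.
On the event $U_{l-1}=u$, generate $z$ from $c_l$ according to the resulting coupling, using new randomness.
By the data processing inequality, and since $v_t$ does not decrease distances,
\[\II(J;z\mid U_{l-1})\le\II(c_l;z\mid U_{l-1})\le\frac{6\,\E w(U_{l-1})}{r_l},\qquad
\E|c_lz|^2\le\frac{r_l\,\E w(U_{l-1})}3.\]
Proposition~\ref{prop:merge} gives
\[h_l\le\frac{12\,\E w(U_{l-1})}{r_l}+\frac\eps L\le\frac{12\,\E\,W(v_{U_L},\mu_{U_{l-1}})}{r_l}+\frac\eps L.\]
Summing over $l<L$ and applying Corollary~\ref{cor:width}, we get
\[0.98\,h=h-2\eps\le12\sqrt{160\,nh}.\]
Hence $\ln m=h\le24000\,n$.
\end{proof}

\section{Properties of optimal trees}\label{sec:opt}

The coefficient of $\E|c_{l-1}c_l|^2$ in the energy is
\[\lambda_l=2^{-l}r_l^{-2},\qquad\text{so that}\quad\lambda_{l+1}=8\lambda_l.\]
In a balanced tree, at every node of level $l$ with $1\le l<L$, the point $c_l$ therefore minimizes the function
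$x\mapsto|xc_{l-1}|^2+8\,\E[\,|xc_{l+1}|^2\mid U_l]$.
By Lemma~\ref{lem:bary}, for all $x\in A$
\begin{equation}\label{eq:balance}
|xc_{l-1}|^2+8\,\E[\,|xc_{l+1}|^2\mid U_l]\le9|xc_l|^2+|c_{l-1}c_l|^2+8\,\E[\,|c_lc_{l+1}|^2\mid U_l].
\end{equation}
At a leaf, $c_L$ is a point of $F_J$ closest to $c_{L-1}$. By Lemma~\ref{lem:foot}, for all $x\in A$
\begin{equation}\label{eq:leaf}
|xc_{L-1}|^2\le|xc_L|^2+|c_{L-1}c_L|^2.
\end{equation}
This is the only place where extremality is used.

Set $D_l=\sum_{j=l}^L2^{l-j}d_j$. Then $d_l\le D_l\le\sum_j d_j$ and $\sum D_l\le2\sum d_l$.
By the triangle inequality and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tail}
\E|c_{l-1}c_L|^2\le\Bigl(\sum_{j=l}^Lr_j\sqrt{d_j}\Bigr)^2\le r_l^2D_l\sum_{i\ge0}8^{-i}=\tfrac87\,r_l^2D_l.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:short}}

First consider the tree in which $U_1=\dots=U_L=J$ and $c_1=\dots=c_L$ is a point of $F_J$ closest to $c_0$.
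Its energy is at most $\frac12(h+\eps)$. Hence an optimal tree has $d_1\le h+2\eps$.

Now let $2\le l\le L$. We modify the optimal tree by letting the branching at level $l$ happen one step earlier; that is, we replace $U_{l-1}$ by $U_l$ and $c_{l-1}$ by $c_l$.
Mark the quantities of the new tree by primes. Only the levels $l-1$ and $l$ change, and
\[h'_{l-1}=h_{l-1}+h_l,\qquad h_l'=d_l'=0,\qquad d'_{l-1}=\E|c_{l-2}c_l|^2/r_{l-1}^2.\]
Inequality \eqref{eq:balance} at level $l-1$ with $x=c_{l-2}$ gives $d'_{l-1}\le\frac54d_{l-1}+\frac1{16}d_l$.
Since $2^l\mathcal E\le2^l\mathcal E'+\eps/L$, we obtain
\[d_l\le h_l+2(d'_{l-1}-d_{l-1})+\frac\eps L\le h_l+\tfrac12d_{l-1}+\tfrac18d_l+\frac\eps L.\]
Put $S=d_1+\dots+d_L$. Summation over $l\ge2$ yields $\frac78(S-d_1)\le h+\frac12S+\eps$. Thus
\[S\le5h+\tfrac{22}3\eps\le6h.\]

The second statement is the only place where disjointness is used.
Fix $\alpha>0$. By \eqref{eq:tail} we have $\E|c_0c_L|^2\le7r^2h$.
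So there is a compact ball $B$, independent of $L$, that contains $c_L$ with probability at least $1-\alpha$.
Choose $\delta>0$ so that the disjoint compact sets $F_i\cap B$ are at distance at least $2\delta$ from each other.
Since $\E|c_{L-1}c_L|^2\le6r_L^2h$, for large $L$ we have $|c_{L-1}c_L|<\delta$ with probability at least $1-\alpha$.
When both events occur, $J$ is the only index $i$ such that $F_i\cap B$ is at distance less than $\delta$ from $c_{L-1}$.
So $J$ can be guessed from $U_{L-1}$ with probability of error at most $2\alpha$.
If $\alpha$ is small enough, Fano's inequality gives $h_L=\HH(J\mid U_{L-1})\le\eps$.
\qed

\subsection{Proof of Proposition~\ref{prop:merge}}

We modify the tree so that only $z$ is revealed at level $l$, and the rest of $U_l$ is postponed to level $l+1$. Namely, set
\[U_l'=(U_{l-1},z),\qquad c_l'=z,\qquad U_j'=(U_j,z)\ \text{ for }j>l,\]
and keep everything else. This is again a tree.
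By conditional independence, $\HH(J\mid U_j')=\HH(J\mid U_j)$ for $j>l$.
So only the terms of levels $l$ and $l+1$ in the energy change, and
\[h_l'=\II(J;z\mid U_{l-1}),\qquad h'_l+h'_{l+1}=h_l+h_{l+1}.\]
Conditional independence also allows us to substitute $x=z$ in \eqref{eq:balance} and take expectations. This gives
\[2d_l'+d'_{l+1}\le2d_l+d_{l+1}+\frac{18\,\E|c_lz|^2}{r_l^2}.\]
It remains to insert these relations into $2^{l+1}\mathcal E\le2^{l+1}\mathcal E'+\eps/L$.
\qed

\section{Distant levels form almost non-acute angles}\label{sec:key}

In this section we prove Key Lemma~\ref{key}.
For $x\in A$ and $1\le l\le L$ define the random variables
\begin{gather*}
e_l=\lambda_l|c_{l-1}c_l|^2,\qquad
\sigma_l=\E[e_l+\dots+e_L\mid U_l],\\
\delta_l(x)=\lambda_l\bigl(|xc_l|^2-|xc_{l-1}|^2\bigr),
\end{gather*}
and set $e_{L+1}=\delta_{L+1}(x)=0$. Note that $\E e_l=2^{-l}d_l$ and $\E\sigma_l=2^{-l}D_l$.

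\begin{lem}\label{lem:super}
In a balanced tree, for all $x\in A$, $1\le k\le L$ and $k\le j\le L+1$,
\[\E[\delta_j(x)\mid U_k]\le\delta_k(x)+2\sigma_k.\]
In particular, $\delta_k(x)\ge-2\sigma_k$.
\end{lem}

\begin{proof}
After multiplication by $\lambda_l$, inequality \eqref{eq:balance} for $l<L$ and inequality \eqref{eq:leaf} for $l=L$ take the form
\[\E[\delta_{l+1}(x)\mid U_l]\le\delta_l(x)+e_l+\E[e_{l+1}\mid U_l].\]
Take expectations given $U_k$ and sum over $k\le l<j$. The last statement is the case $j=L+1$.
\end{proof}

The lemma is used in two ways. Along an edge, the distance from \emph{any} point cannot decrease much. Along a random branch, the distance from a point chosen \emph{in advance} cannot increase much on average.

\begin{proof}[Proof of Key Lemma~\ref{key}]
Write $v=v_{U_L}$ and $o=c_L$.
The pairs $(c_{l-1},y_l)$ and $(c_{l-1},c_l)$ have the same law. By \eqref{eq:V} with $x=y=y_l$, the triangle inequality and \eqref{eq:tail},
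\begin{equation}\label{eq:diag}
\E|v(y_l)|^2\le\E|oy_l|^2\le\bigl(1+\sqrt{8/7}\bigr)^2r_l^2D_l\le5r_l^2D_l.
\end{equation}
Let $k<l$. By \eqref{eq:V},
\begin{equation}\label{eq:three}
\begin{split}
2\langle v(y_k),v(y_l)\rangle\le|oy_l|^2
&+\bigl(|y_kc_{l-1}|^2-|y_ky_l|^2\bigr)\\
&+\bigl(|y_ko|^2-|y_kc_{l-1}|^2\bigr).
\end{split}
\end{equation}
The first term is estimated in \eqref{eq:diag}.

For the second term, put $\tau(c,y)=\sup_{x\in A}(|xc|^2-|xy|^2)$.
The last statement of Lemma~\ref{lem:super} says that $\tau(c_{l-1},c_l)\le2\sigma_l/\lambda_l$. Therefore
\begin{equation}\label{eq:second}
\E\bigl(|y_kc_{l-1}|^2-|y_ky_l|^2\bigr)\le\E\,\tau(c_{l-1},y_l)=\E\,\tau(c_{l-1},c_l)\le2r_l^2D_l.
\end{equation}

For the third term, note that the law of $y_k$ given $U_L$ depends only on $U_{k-1}$.
So $y_k$ is conditionally independent of $U_L$ given $U_k$, and we may substitute $x=y_k$ in Lemma~\ref{lem:super}.
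Since $\E|y_kc_{k-1}|^2=r_k^2d_k$ and $\E|y_kc_k|^2\le4r_k^2d_k$, we have $\E\delta_k(y_k)\le3\cdot2^{-k}d_k$.
It follows that $\E\delta_j(y_k)\le5\cdot2^{-k}D_k$ for all $j\ge k$. Hence
\begin{equation}\label{eq:third}
\E\bigl(|y_ko|^2-|y_kc_{l-1}|^2\bigr)=\sum_{j=l}^L\frac{\E\delta_j(y_k)}{\lambda_j}
\le\frac87\cdot\frac{5\cdot2^{-k}D_k}{\lambda_l}\le6\cdot2^{l-k}r_l^2D_k.
\end{equation}

Combining \eqref{eq:diag}--\eqref{eq:third} and using $r_l/r_k=4^{k-l}$, we get
\[2\,\E\Bigl\langle\frac{v(y_k)}{r_k},\frac{v(y_l)}{r_l}\Bigr\rangle\le7\cdot4^{k-l}D_l+6\cdot2^{k-l}D_k.\]
Summing over the pairs $k<l$ and adding the diagonal terms, we conclude that
\[\E\Bigl|\sum_{l<L}\frac{v(y_l)}{r_l}\Bigr|^2\le\Bigl(5+\frac73+6\Bigr)\sum D_l\le\frac{80}3\sum d_l.\qedhere\]
\end{proof}

This completes the proof of Theorem~\ref{main1}.

\section{Spaces with curvature $\ge-1$}\label{sec:hyp}

In this section we prove Theorem~\ref{main2}. Let $A$ be an $n$-dimensional space with curvature $\ge-1$. Set
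\[\dd(x,y)=\sqrt{2\ln\cosh|xy|}.\]
The function $t^{-2}\ln\cosh t=\int_0^1t^{-1}\tanh(st)\,ds$ decreases. Hence $\dd$ is a metric and $\dd(x,y)\le|xy|$.
This metric is proper and defines the same closest points as the original one.

\begin{lem}\label{lem:hyp}
Lemmas~\ref{lem:foot} and \ref{lem:bary} hold for the metric $\dd$.
For a finite set $P\subset A$ and $o\in A$ there is a map $v\colon P\to\RR^n$ that satisfies \eqref{eq:V} for the metric $\dd$ and such that
\[\dd(x,y)\le3\,|v(x)-v(y)|\qquad\text{whenever }\dd(o,x)\le1\text{ and }\dd(o,y)\le1.\]
\end{lem}

\begin{proof}
Let $u_c(x)\in T_c$ be the vector of length $\tanh|cx|$ tangent to $[cx]$. The hinge comparison is
\[\cosh|xy|\le\cosh|cx|\cdot\cosh|cy|\cdot\bigl(1-\langle u_c(x),u_c(y)\rangle\bigr).\]
Taking logarithms, we get
\[\dd(x,y)^2\le\dd(c,x)^2+\dd(c,y)^2-2\langle u_c(x),u_c(y)\rangle.\]
The proofs of Lemmas~\ref{lem:foot} and \ref{lem:bary} apply word for word, with this inequality in place of \eqref{eq:hinge} and $u_c$ in place of $\log_c$.

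If $T_o=\RR^n$, take $v=u_o$. As a map into the Klein model of hyperbolic space, $v$ does not decrease the original distances, and it preserves the distance from $o$.
The points with $\dd(o,x)\le1$ are sent to the ball $\{1-|v|^2\ge1/e\}$. On this ball the Klein metric is at most $e<3$ times the Euclidean one.
For general $o$, pass to a limit of such maps; the limit has the same properties as a map into hyperbolic space.
\end{proof}

\begin{prop}\label{prop:ball}
A ball of radius $10^{-4}$ in $A$ meets at most $\exp(10^6n)$ pairwise disjoint extremal subsets.
\end{prop}

\begin{proof}
Suppose that $F_1,\dots,F_m$, $m\ge2$, meet the ball, and let $c_0$ be its center.
In this proof all distances are measured in the metric $\dd$.
We use Notation~\ref{not} with $r^2h=10^{-6}$; this is allowed since $\eps r^2=10^{-8}$.
By Lemma~\ref{lem:hyp}, Propositions~\ref{prop:short} and \ref{prop:merge} and Corollary~\ref{cor:width} remain valid.
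Choose an optimal tree with $h_L\le\eps$, and take the maps $v_t$ from Lemma~\ref{lem:hyp}.

Fix $1\le l<L$. Given a node $u$ of level $l-1$, call a point \emph{near} if it is within distance $\frac12$ of $c_{l-1}(u)$.
Call $u$ \emph{good} if, given $U_{l-1}=u$, the point $c_L$ is near with probability at least $\frac12$.
For a good node $u$, let $w(u)$ be the minimum of $W(v_t,\mu_u)$ over the leaves $t$ descending from $u$ for which $c_L(t)$ is near. For other nodes put $w(u)=0$.
Widths are nonnegative, so
\begin{equation}\label{eq:half}
\E w(U_{l-1})\le2\,\E\,W(v_{U_L},\mu_{U_{l-1}}).
\end{equation}

At a good node, generate $z'$ from $c_l$ by Lemma~\ref{lem:gauss}, applied to a minimizing map $v_t$ with $\rho=r_l/18$. At other nodes put $z'=c_{l-1}$.
Set $\chi=0$ if $U_{l-1}$ is good and both $c_l$ and $z'$ are near, and $\chi=1$ otherwise.
At a good node $z'$ has the same conditional law as $c_l$. So Markov's inequality and \eqref{eq:tail} give
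\[p_l:=\PP(\chi=1)\le10r_l^2D_l+4r_l^2d_l+4r_l^2d_l\le108\,r_l^2h.\]
Thus $\sqrt{p_l}\le0.011\cdot4^{1-l}$.

Define $z=z'$ if $\chi=0$ and $z=c_l$ if $\chi=1$. By Lemma~\ref{lem:hyp},
\[\E\,\dd(c_l,z)^2\le9\cdot2\rho\,\E w(U_{l-1})=r_l\,\E w(U_{l-1}).\]
By the chain rule and the estimates $\HH(\chi)\le2\sqrt{p_l}$ and $h\ge\ln2$,
\[\II(J;z\mid U_{l-1})\le\II(J;z'\mid U_{l-1})+\HH(\chi)+p_lh\le\frac{18\,\E w(U_{l-1})}{r_l}+4h\sqrt{p_l}.\]
Now Proposition~\ref{prop:merge} gives
\[h_l\le\frac{36\,\E w(U_{l-1})}{r_l}+4h\sqrt{p_l}+\frac\eps L.\]
Sum over $l<L$ and apply \eqref{eq:half} and Corollary~\ref{cor:width}.
We get $0.98h\le72\sqrt{160nh}+0.06h$, whence $h\le10^6n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Spaces of dimension $n\le1$ are covered by Theorem~\ref{main1}, so let $n\ge2$.
As in the proof of Lemma~\ref{lem:hyp}, a finite subset of a ball of radius $R$ in $A$ can be mapped into a hyperbolic ball of radius $R$ without decreasing distances.
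Comparing hyperbolic volumes, we see that a $10^{-4}$-separated subset has at most $n\,(2\cdot10^4)^ne^{(n-1)(R+1)}$ points.
So this many balls of radius $10^{-4}$ cover the given ball, and Proposition~\ref{prop:ball} applies to each of them.
\end{proof}

To see that the rate in $R$ is optimal, take a maximal $2$-separated subset of a sphere of radius $R$ in hyperbolic $n$-space. For large $R$ it has at least $c(n)e^{(n-1)R}$ points.
From each of these points, the others are seen at an angle at most $\arccos(\tanh1)<\pi/4$ to the radius. Hence all of them are extremal points of their convex hull.

\section{Maximal finite subgroups}\label{sec:groups}

In this section we prove Theorem~\ref{main3}. The actions are not assumed to be faithful.

\begin{proof}[Proof of part 1]
The quotient $A=\RR^n/\Gamma$ is nonnegatively curved.
For a maximal finite subgroup $H$, let $F_H\subset A$ be the image of the nonempty affine subspace $\Fix H$.
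The translates of $\Fix H$ under $\Gamma$ form a locally finite family, so $F_H$ is closed.
Each point of $\Fix H$ has stabilizer exactly $H$. Hence nonconjugate maximal finite subgroups give disjoint sets.

By Theorem~\ref{main1}, it remains to check that $F_H$ is extremal.
Let $q\notin F_H$ and let $p$ be a point of local minimum of $\dist_q|_{F_H}$. Lift a shortest path $[pq]$ to a segment $[\tilde p\tilde q]$ with $\tilde p\in\Fix H$.
This segment is perpendicular to $\Fix H$, so $\sum_{\gamma\in H}(\gamma\tilde q-\tilde p)=0$.
Therefore every vector at $\tilde p$ makes an angle $\le\pi/2$ with one of the segments from $\tilde p$ to $\gamma\tilde q$. That is, $p$ is critical for $\dist_q$.
\end{proof}

\begin{lem}\label{lem:ext}
Let $N$ be a normal subgroup of a virtually polycyclic group $\Gamma$.
Let $\Delta_1,\dots,\Delta_s$ be the preimages in $\Gamma$ of representatives of the conjugacy classes of maximal finite subgroups of $\Gamma/N$. Then
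\[M(\Gamma)\le M(\Delta_1)+\dots+M(\Delta_s).\]
\end{lem}

\begin{proof}
The group $\Gamma/N$ is virtually torsion-free, so each of its finite subgroups lies in a maximal one.
Hence every maximal finite subgroup of $\Gamma$ is conjugate to a subgroup of some $\Delta_j$, and this subgroup is maximal finite in $\Delta_j$.
\end{proof}

\begin{proof}[Proof of part 2]
We use induction on $n$; for finite groups $M(\Gamma)=1$.
An infinite virtually polycyclic group has a normal subgroup $N\cong\ZZ^k$ with $k\ge1$ \cite[Chapter 1]{Seg}.
In Lemma~\ref{lem:ext} we then have $s\le C^{n-k}$ by the induction hypothesis.
Each $\Delta_j$ is a finite extension of $\ZZ^k$, so it acts on $\RR^k$ properly discontinuously by isometries.
By part 1, $M(\Delta_j)\le C^k$.
\end{proof}

\begin{proof}[Proof of part 3]
The quotient $A/G$ is nonnegatively curved. For a closed subgroup $H\subset G$ with $\Fix H\ne\varnothing$, the image of $\Fix H$ in $A/G$ is extremal \cite[4.2]{PP}.
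As in part 1, nonconjugate maximal isotropy groups give disjoint images.
The set $\Fix G$ is homeomorphic to its image. Both statements now follow from Theorem~\ref{main1}.
\end{proof}

\section{Comments and open questions}

In \cite{Leb} the conjecture is stated for affine actions.
A virtually polycyclic group that acts properly discontinuously on $\RR^n$ has Hirsch length at most $n$, so Theorem~\ref{main3} covers all such actions.

Lemma~\ref{lem:ext} also says something about the sharp constant.
Suppose that the point group of a crystallographic group $\Gamma$ preserves a proper nonzero subspace $V$ spanned by lattice vectors, and let $N$ be the group of translations in $\Gamma$ along $V$.
Then $\Gamma/N$ acts on $\RR^n/V$, and each $\Delta_j$ acts on an affine subspace parallel to $V$. Up to finite kernels, these actions are crystallographic.
So, by induction, it suffices to prove Conjecture~\ref{conj} for point groups that are irreducible over $\mathbb Q$.

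This reduction preserves the class of abelian point groups, and in an irreducible abelian point group no nontrivial element fixes a nonzero vector.
Hence Perelman's bound implies the conjecture for all crystallographic groups with abelian point group.
The general case would follow from a positive answer to the first of the questions below.

\begin{question}
Does Theorem~\ref{main1} hold with $C=2$?
\end{question}

\begin{question}
Is the number of all primitive extremal subsets (see \cite{PP}) of an $n$-dimensional nonnegatively curved space at most exponential in $n$? For the cube it is $3^n$.
\end{question}

Our proof does not apply to the second question. If the sets $F_i$ intersect, leaves with different values of $J$ may be sent to one point, and the last level of the tree can carry a large part of the information.

\end{document}
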